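# Dynamical large deviations for the Coulomb gas in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a full large deviation principle for the empirical measure of the trajectories of $N$ Brownian particles on $\mathbb T^d$ with mean-field Coulomb repulsion. It holds for every $d\ge2$, at every positive temperature, and without cutoff. The proof treats the question as a mean-field optimal control limit in the sense of Fornasier and Solombrino. The main new tool is a pointwise maximal inequality for the electric field of a positive charge.

## 1. Introduction

Fix $d\ge2$ and $\sigma,T>0$. On $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ let $-\Delta g=\delta_0-1$, $\int g=0$, and $K=-\nabla g$. The function $g$ is even, bounded below, and tends to $+\infty$ at $0$. Moreover $|K(x)|\le C|x|^{1-d}$ and $|\nabla K(x)|\le C|x|^{-d}$, where $|x|$ is the distance to $0$. The Coulomb gas evolves by
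$$
dX_i=F_i\,dt+\sqrt{2\sigma}\,dW_i,\qquad F_i=\frac1N\sum_{j\ne i}K(X_i-X_j).\tag{1}
$$
Its energy is $\mathcal H_N=\frac1{2N^2}\sum_{i\ne j}g(x_i-x_j)$. Put $\Omega=C([0,T];\mathbb T^d)$ and $L_N=\frac1N\sum_i\delta_{X_i(\cdot)}\in\mathcal P(\Omega)$. The problem is to prove a large deviation principle (LDP) for $L_N$, or at least for its time marginals $L_{N,t}$.

### Best previous results

For regular interactions the LDP is due to Dawson and Gärtner [6]; see [4] for path space. For singular interactions the following is known.

- Hoeksema, Holding, Maurelli and Tse [14] treat potentials less singular than the logarithm.
- For the logarithm in $d=1$, Guionnet and Zeitouni [12] treat Dyson Brownian motion. Fontbona [9] proves an upper bound and a partial lower bound at fixed noise.
- Chen and Ge [5] prove the LDP for the marginals of two-dimensional stochastic vortices.
- For $d\ge3$ the best result is that of Hess-Childs [13], for the marginals of periodic Riesz gases $g\sim|x|^{-s}$ with $0\le s<d-2$. It assumes well-prepared data with a bounded limiting density. It gives the full LDP for $s=0$, the logarithm. For $s>0$ the lower bound is restricted to paths with extra Sobolev regularity. The Coulomb exponent $s=d-2$ is excluded.

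For the Coulomb gas in $d\ge3$, laws of large numbers are known: see Bresch, Jabin and Wang [3], and Li and Liu [17] for path space over $\mathbb R^3$. To my knowledge, neither half of the LDP was known.

### Results

For $\mu\in\mathcal P(\mathbb T^d)$ let $E_\mu(x)=\int K(x-y)\,\mu(dy)$ where the integral converges absolutely, which is almost everywhere, and $E_\mu(x)=0$ elsewhere. Set
$$
J(\mu)=\int|E_\mu|^2d\mu,\qquad \mathcal E(\mu)=\frac12\iint g(x-y)\,d\mu\,d\mu .
$$
We write $H(\cdot|\cdot)$ for relative entropy and $\operatorname{Ent}=H(\cdot|\mathrm{Leb})$.

Let $\mathcal D$ be the set of $Q\in\mathcal P(\Omega)$ under which the canonical process satisfies $dX=\beta_t\,dt+\sqrt{2\sigma}\,dW$ in its own filtration, with
$$
\mathbb E_Q\int_0^T|\beta_t|^2dt+\int_0^TJ(Q_t)\,dt<\infty .
$$
Define the action
$$
\mathcal A(Q)=\frac1{4\sigma}\,\mathbb E_Q\int_0^T|\beta_t-E_{Q_t}(X_t)|^2dt\quad\text{on }\mathcal D,\qquad \mathcal A=+\infty\quad\text{off }\mathcal D .
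$$

We consider two kinds of initial data.

**(D)** The initial points are deterministic and distinct, $\sup_N\mathcal H_N(X(0))<\infty$, and $L_{N,0}\to\gamma$ with $E_\gamma\in L^\infty$. Put $I_0(\gamma)=0$ and $I_0=+\infty$ elsewhere. Every density $\gamma\in L^q$ with $q>d$ is allowed, and the energies need not converge to $\mathcal E(\gamma)$.

**(G)** The initial law is the invariant Gibbs measure $\pi^N=\mathcal Z_N^{-1}e^{-N\mathcal H_N/\sigma}dx$. Put $I_0=\operatorname{Ent}+\mathcal E/\sigma$.

**Theorem 1.** *Under (D) or (G), $L_N$ satisfies the LDP in the weak topology of $\mathcal P(\Omega)$, with speed $N$ and good rate function*
$$I(Q)=I_0(Q_0)+\mathcal A(Q).$$
*Consequently $(L_{N,t})_t$ satisfies the LDP in $C([0,T];\mathcal P(\mathbb T^d))$ with good rate function*
$$
I_0(\mu_0)+\inf\Big\{\frac1{4\sigma}\int_0^T\!\!\int|u|^2d\mu_t\,dt:\ \partial_t\mu=\sigma\Delta\mu-\operatorname{div}\big(\mu(E_\mu+u)\big)\Big\}\tag{2}
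$$
*if $\int_0^TJ(\mu_t)\,dt<\infty$, and $+\infty$ otherwise.*

A *controlled system* is a collision-free solution of $dX_i=(F_i+u_i)\,dt+\sqrt{2\sigma}\,dW_i$ on some filtered space, with progressively measurable controls of finite cost
$$
\mathcal C_N=\frac1{4\sigma N}\sum_i\mathbb E\int_0^T|u_i|^2dt .
$$
A *feedback* is a bounded progressively measurable map $f:[0,T]\times\Omega\to\mathbb R^d$ that is continuous in $\omega$ for each $t$.

**Theorem 2.** *Assume (D) and let $\Phi\in C_b(\mathcal P(\Omega))$. The infimum of $\mathcal C_N+\mathbb E\Phi(L_N)$ over controlled systems converges to $\min(I+\Phi)$. For each $\varepsilon>0$ there is one feedback $f$ such that $u_i=f(X_i)$ is $\varepsilon$-optimal for all large $N$.*

Both theorems rest on the following inequality. Functions on the torus are extended periodically, $\langle\cdot\rangle_B$ denotes the Lebesgue average over $B$, and $0/0=0$.

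**Theorem 3.** *For every probability density $\mu\in L^2(\mathbb T^d)$ and every $x$,*
$$
\sup_{r>0}\,\langle|E_\mu|\rangle_{B(x,r)}\le C_d\Big(1+\sup_{0<r<1/2}\frac1{\mu(B(x,r))}\int_{B(x,r)}|E_\mu|\,d\mu\Big).\tag{3}
$$

The constant depends only on $d$. Unlike the usual Cotlar inequalities, (3) involves no bound on the densities $r^{1-d}\mu(B(x,r))$.

### Method

Fornasier and Solombrino [11] connect $N$-particle control problems to their mean-field limit by $\Gamma$-convergence; see also [10]. Compactness and lower semicontinuity give the liminf inequality. For the recovery sequence, they apply one regular feedback to every particle and use uniqueness for the limit equation.

We apply this scheme to relative entropy, which is a control cost as in [4]. Here the force is singular, and no regularity can be imposed on the controls. So we must prove that laws produced by feedbacks approximate every law of finite action, together with its action. The difficulty is that $J(\mu)$ may be finite only because of cancellations, which smoothing $\mu$ could destroy. Theorem 3 rules this out.

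The proof of Theorem 3 uses the Poisson equation. It does not close the gap left in [13] for $0<s<d-2$.

## 2. Proof of the maximal inequality

In this section $C$ depends only on $d$, and "subharmonic" is meant in the sense of distributions. Let $\mathsf k(z)=z/(|S^{d-1}||z|^d)$ be the gradient of the fundamental solution of $\Delta$ on $\mathbb R^d$. Fix $1<p<d/(d-1)$, so that $p<2$.

Modifying a measure variationally before applying the maximum principle is an idea from [8, 19]. Blow-up arguments for Riesz transforms appear in [15], and a different obstacle problem is used in [20]. Our first lemma uses a variational inequality for a *skew-adjoint* operator.

**Lemma 4.** *Let $B\subset\mathbb R^d$ be a ball, $0\le\mu\in L^2(B)$, and $E\in H^1(B;\mathbb R^d)$ with $\Delta E=\nabla\mu$. For every unit vector $e$ and every $\lambda>0$ there is $\xi$ with $0\le\xi\le\mu 1_B$ such that*
$$
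\|\xi\|_1\le\frac1\lambda\int_B|E|\,d\mu\qquad\text{and}\qquad (e\cdot E-e\cdot\mathsf k*\xi-\lambda)_+\ \text{ is subharmonic in }B .
$$

*Proof.* The operator $S\xi=e\cdot\mathsf k*\xi$ is bounded and skew-adjoint on $L^2(B)$, hence monotone. The set $\mathcal K=\{0\le\zeta\le\mu\}$ is closed, bounded and convex. By the Browder–Hartman–Stampacchia theorem, the variational inequality for a continuous monotone operator on such a set has a solution. Thus there is $\xi\in\mathcal K$ such that $v=e\cdot E-\lambda-S\xi$ satisfies
$$\int_B v(\zeta-\xi)\le0\qquad\text{for all }\zeta\in\mathcal K.$$
It follows that $\xi=\mu$ a.e. on $\{v>0\}$. Taking $\zeta=0$ and using $\int\xi\,S\xi=0$ gives $\lambda\int\xi\le\int (e\cdot E)\,\xi\le\int_B|E|\,d\mu$.

Since $\xi\in L^2$, we have $v\in H^1(B)$ and $\Delta v=\partial_e(\mu-\xi)$. Let $0\le\varphi\in C_c^\infty(B)$ and $\psi(s)=\min(s_+/\varepsilon,1)$. The gradient of $\varphi\psi(v)$ vanishes a.e. on $\{v\le0\}$, and $\mu-\xi$ vanishes a.e. on $\{v>0\}$. Therefore
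$$
\int\nabla v\cdot\nabla(\varphi\psi(v))=\int(\mu-\xi)\,\partial_e(\varphi\psi(v))=0 .
$$
As $\psi'\ge0$, this gives $\int\psi(v)\nabla v\cdot\nabla\varphi\le0$. Letting $\varepsilon\to0$ yields $\int\nabla v_+\cdot\nabla\varphi\le0$. ∎

Put $q=1-2^{-d-1}$ and fix $\alpha\in(0,1)$ with $3^{2\alpha}q<1$. The next proof is an elementary version of the two-phase argument of [1].

**Lemma 5.** *Let $E\in L^1_{loc}(\mathbb R^d;\mathbb R^d)$ be curl-free, with $\langle|E|\rangle_{B_R}=O(R^\alpha)$ as $R\to\infty$. If $(e\cdot E)_+$ is subharmonic for every unit vector $e$, then $E$ is constant.*

*Proof.* Fix $e$. Both functions $w_\pm=(\pm e\cdot E)_+$ are subharmonic, so $h_\pm(R)=\operatorname{ess\,sup}_{B_R}w_\pm=O(R^\alpha)$.

For each $R$, one of $w_\pm$ vanishes on at least half of $B_R$. For $y\in B_R$ we have $B_R\subset B(y,2R)\subset B_{3R}$. The mean value inequality therefore gives $h(R)\le q\,h(3R)$ for that function. Hence
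$$(h_+h_-)(R)\le q\,(h_+h_-)(3R).$$
Iterating gives $h_+h_-\equiv0$. So each $e\cdot E$ has one sign.

Suppose that the essential range of $E$ contained nonzero vectors $y,y'$ with different directions. Then $e\cdot E$ would take both signs for $e$ parallel to $y/|y|-y'/|y'|$. Hence $E=fe_0$ for a unit vector $e_0$ and some $f\ge0$.

Since $E$ is curl-free, $f$ depends only on $e_0\cdot x$. It is subharmonic, hence convex. It grows sublinearly, so it is constant. ∎

**Proof of Theorem 3.** Take $x=0$, write $E=E_\mu\in H^1$, and let $m$ be the supremum on the right of (3). Radii $r\ge1/2$ are covered by $\|E\|_{L^1(\mathbb T^d)}\le C$. Fix $r_0<1/2$.

*Step 1: choice of scale.* Let $\theta(s)=s^{1-d}\mu\{y\in\mathbb T^d:|y|\le s\}$. Choose $r\ge r_0$ maximizing $\theta(s)s^{-\alpha}$ over $s\ge r_0$, and put $\Theta=\theta(r)$. Then
$$
\theta(s)\le\Theta\,(s/r)^\alpha\quad(s\ge r_0),\qquad \Theta\ge r^\alpha/C,\tag{4}
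$$
where the second bound comes from $s=\sqrt d$.

Let $c(s)=\int_{|y|>2s}K(-y)\,d\mu(y)$. For $r_0\le s<1/2$, use Minkowski's inequality for the charge in $\{|y|\le2s\}$ and the bound on $\nabla K$ for the rest. This gives
$$
\langle|E-c(s)|^p\rangle_{B_s}^{1/p}\le C\sum_{j\ge1}2^{-j}\theta(2^js)\le C\Theta\,(s/r)^\alpha .
$$
Also $|c(s)-c(s')|\le C\theta(2s')$ for $s\le s'\le2s$. Put $c=c(r)$ and sum over the dyadic scales between $s$ and $r$:
$$
\langle|E-c|^p\rangle_{B_s}^{1/p}\le C\Theta\max(1,s/r)^\alpha\qquad(r_0\le s<1/2).\tag{5}
$$
In particular $\langle|E|\rangle_{B_{r_0}}\le|c|+C\Theta$. It suffices to prove $|c|+\Theta\le C(1+m)$.

*Step 2: blow-up.* Suppose this fails. Then for each $n$ there are data $\mu,r_0$ with $|c|+\Theta\ge n(1+m)$. Since $|c|+\Theta\le Cr^{1-d}$, the corresponding scales $r=r_n$ tend to $0$. For the $n$-th data put
$$
E_n(y)=\frac{E(ry)}\Theta,\qquad \mu_n(y)=\frac{r\mu(ry)}\Theta,\qquad c_n=\frac c\Theta,\qquad \varepsilon_n=\frac r\Theta .
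$$
Then $E_n\in H^1_{loc}$ is curl-free and $\operatorname{div}E_n=\mu_n-\varepsilon_n$, so $\Delta E_n=\nabla\mu_n$. We have $\mu_n(B_1)=1$, and $\varepsilon_n\to0$ by (4). For $1\le R<1/(2r_n)$, (4), (5) and the definition of $m$ give
$$
\mu_n(B_R)\le R^d,\qquad \langle|E_n-c_n|^p\rangle_{B_R}^{1/p}\le CR^\alpha,\qquad \int_{B_R}|E_n|\,d\mu_n\le\frac{R^d(1+|c_n|)}n.\tag{6}
$$
Fix $\chi\in C_c^\infty(B_2)$ with $1_{B_1}\le\chi\le1$.

*Step 3: $c_n$ is bounded.* Suppose that $\ell=|c_n|\to\infty$ along a subsequence. Apply Lemma 4 in $B_4$ with $\lambda\ge\ell$. For large $n$ we have $\|\xi\|_1\le\ell/\lambda\le1$, and so $\|\mathsf k*\xi\|_{L^p(B_4)}\le C\ell/\lambda$.

The subharmonic function of Lemma 4 has $L^1(B_4)$ norm at most $C\ell$. It is therefore at most $C_1\ell$ on $B_2$, with $C_1\ge1$. For $\lambda\ge C_1\ell$ it follows that
$$
|B_2\cap\{e\cdot E_n>3\lambda\}|\le|B_2\cap\{|\mathsf k*\xi|>\lambda\}|\le C\ell^p\lambda^{-2p}.
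$$
Take $e=\pm e_1,\dots,\pm e_d$ and integrate in $\lambda$, using $2p>2$. With $C_2=3\sqrt d\,C_1$ we get
$$\int_{B_2\cap\{|E_n|>C_2\ell\}}|E_n|^2\le C\ell^{2-p}.$$
Put $V=E_n-c_n$. On the set in this integral, $|V|\le2|E_n|$. On the rest of $B_2$, $|V|^2\le C\ell^{2-p}|V|^p$. By (6),
$$\int_{B_2}|V|^2\le C\ell^{2-p}=o(\ell).$$

Since $V$ is curl-free and in $H^1$,
$$\operatorname{div}\big(V\otimes V-\tfrac12|V|^2\,\mathrm{Id}\big)=V(\mu_n-\varepsilon_n).$$
Testing with $\chi$ gives $\int\chi V\,d\mu_n=o(\ell)$. By (6), also $\int\chi E_n\,d\mu_n=o(\ell)$. But the difference of these vectors is $c_n\int\chi\,d\mu_n$, of norm at least $\ell$. This is a contradiction.

*Step 4: the limit.* The sequence $E_n$ is now precompact in $L^1_{loc}$. Indeed, $\mathsf k*(1_{B_R}(\mu_n-\varepsilon_n))$ is precompact by the Kolmogorov–Riesz criterion. Its difference with $E_n$ is harmonic in $B_R$ and bounded in $L^1(B_R)$.

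Let $E_\infty$ be a subsequential limit. Apply Lemma 4 in $B_R$ with $\lambda=n^{-1/2}$. By (6), $\|\xi\|_1\to0$. Hence $(e\cdot E_\infty)_+$ is an $L^1(B_R)$ limit of subharmonic functions, for every $e$ and $R$. By (6) and Lemma 5, $E_\infty$ is constant. Then
$$
1\le\int\chi\,d\mu_n=-\int\nabla\chi\cdot E_n+\varepsilon_n\int\chi\longrightarrow0,
$$
a contradiction. ∎

## 3. Laws of finite action

Let $Z$ be $\sqrt{2\sigma}$ times a Brownian motion independent of everything else. Let $p_t$ be the density of $Z_t$ on $\mathbb T^d$, and put $g_\eta=g*p_\eta$ and $K_\eta=K*p_\eta$. For a feedback $b$ and a given initial law, $Q^b$ denotes the law of the weak solution of $dX=b_t(X)\,dt+\sqrt{2\sigma}\,dW$. The law of (1) is $P^N$.

We use two standard facts of Girsanov theory; see [18, Ch. 7] and [16].

**(F1)** Suppose $dX=a_t\,dt+\sqrt{2\sigma}\,dW$ in some filtration and any dimension, with $\mathbb E\int_0^T|a|^2<\infty$. Then the drift of $X$ in its own filtration is $\mathbb E[a_t\mid X_{[0,t]}]$. If $Q^b$ has the same initial law as $X$, the restrictions to $[0,t]$ satisfy
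$$H(\operatorname{Law}X\,|\,Q^b)\le\frac1{4\sigma}\,\mathbb E\int_0^t|a_s-b_s(X)|^2ds .$$

**(F2)** If $H(R|P^N)<\infty$, then $R$ is the law of a controlled system with
$$H(R_0|P_0^N)+N\mathcal C_N\le H(R|P^N).$$
Conversely, for $R_0\ll P^N_0$ and a feedback $f$, there is a controlled system with initial law $R_0$ and $u_i=f(X_i)$, and equality holds for it.

For $d=3$, the next lemma corresponds to an estimate in [17].

**Lemma 6.** *If $Q\in\mathcal D$, then $\mu_t:=Q_t$ belongs to $L^2$ for a.e. $t$.*

*Proof.* For $s>0$ the density $\mu_0*p_s$ is bounded. So (F1) with $b=0$ gives $\operatorname{Ent}(\mu_s)<\infty$.

We have $\partial_t\mu=\sigma\Delta\mu-\operatorname{div}(\mu v)$ with $v_t(x)=\mathbb E[\beta_t|X_t=x]$. Put $\mu^\eta=\mu*p_\eta$. By Cauchy–Schwarz, $|(\mu v)*p_\eta|^2\le\mu^\eta\,\big((\mu|v|^2)*p_\eta\big)$. Therefore
$$
\frac d{dt}\operatorname{Ent}(\mu_t^\eta)\le-\frac\sigma2\int\frac{|\nabla\mu_t^\eta|^2}{\mu_t^\eta}+\frac1{2\sigma}\int|v_t|^2d\mu_t .
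$$
Integrating over $[s,T]$ and letting $\eta\to0$ shows that $\sqrt{\mu_t}\in H^1$ for a.e. $t$.

Fix such a time at which also $J(\mu_t)<\infty$, and drop the index $t$. Let $h=g*\mu-\min g\ge0$, $h^\eta=h*p_\eta$, and $\phi(s)=k(1-e^{-s/k})$. On $[0,\infty)$ the function $\phi$ is concave and $0<\phi'\le1$. Hence
$$
-\Delta\phi(h^\eta)\ge\phi'(h^\eta)\mu^\eta-1,\qquad \int|\nabla\phi(h^\eta)|^2\le\int\phi(h^\eta)(\mu^\eta-1)\le k .
$$
So $\nabla\phi(h^\eta)\rightharpoonup-\phi'(h)E_\mu$ in $L^2$. Test the first inequality with $\mu\wedge M\in H^1$ and use Fatou's lemma:
$$
\int(\mu\wedge M)\,\phi'(h)\,\mu\le1+\int|\nabla(\mu\wedge M)|\,|E_\mu|\le1+2\|\nabla\sqrt\mu\|_2\,J(\mu)^{1/2}.
$$
Let $k,M\to\infty$. ∎

**Lemma 7.** *Let $X$ have law $Q\in\mathcal D$. Then*
$$
\lim_{\eta\to0}\mathbb E\int_0^T|K_\eta*Q_t(X_t+Z_\eta)-E_{Q_t}(X_t)|^2dt=0 .
$$
*The same holds with $Z_\eta$ omitted.*

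*Proof.* Let $E_t^*(x)$ be the left side of (3) for $\mu=Q_t$. By the Besicovitch covering theorem, the centred maximal operator of any measure $\mu$ is bounded on $L^2(\mu)$, with a constant depending only on $d$. Theorem 3 and Lemma 6 therefore give
$$
\mathbb E\int_0^TE_t^*(X_t)^2dt\le C_d\int_0^T(1+J(Q_t))\,dt<\infty .
$$
With $\varphi$ the standard Gaussian density,
$$
K_\eta*Q_t(x+\sqrt{2\sigma\eta}\,z)=\int_{\mathbb R^d}E_{Q_t}(x+\sqrt{2\sigma\eta}\,y)\,\varphi(y-z)\,dy .
$$
The kernel $\varphi(\cdot-z)$ has a radially decreasing majorant of integral at most $C(1+|z|)^d$. So this expression is bounded by $C(1+|z|)^dE_t^*(x)$, and it tends to $E_{Q_t}(x)$ at every Lebesgue point $x$. Since $Q_t$ is absolutely continuous for $t>0$, both claims follow by dominated convergence. ∎

## 4. Compactness and the liminf inequality

**Proposition 8.** *Consider controlled systems with $\sup_N\big(\mathcal C_N+\mathbb E\mathcal H_N(X(0))\big)<\infty$. Then $(L_N)$ is tight. If $L_N$ converges in law to $\mathbf Q$ along a subsequence, then $\mathbf Q\in\mathcal D$ a.s., and along that subsequence*
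$$\mathbb E\mathcal A(\mathbf Q)\le\liminf\mathcal C_N.$$
*If $u_i=f(X_i)$ for a fixed feedback $f$, then a.s. $\mathbf Q$ has drift $f_t(X)+E_{\mathbf Q_t}(X_t)$.*

*Proof. Step 1: dissipation.* Since $\Delta g=1$ away from $0$, Itô's formula gives
$$
d\mathcal H_N=-\frac1N\sum_iF_i\cdot(F_i+u_i)\,dt+\sigma\frac{N-1}N\,dt+d(\text{local martingale}).
$$
For $u=0$, the process $\mathcal H_N-\sigma t$ is a local supermartingale bounded below. This shows that (1) has no collisions and is well posed.

In general, stop when $\mathcal H_N$ exceeds a large level, use Young's inequality, and let the level tend to infinity. We obtain
$$
\frac1N\sum_i\mathbb E\int_0^T|F_i|^2dt\le C.\tag{7}
$$
By (F1) with $b=0$, the law of $X(t)=(X_1,\dots,X_N)(t)$ has entropy at most $CN$ relative to a density bounded by $\|p_t\|_\infty^N$. Hence $\operatorname{Ent}(\operatorname{Law}X(t))\le C_tN$ for $t>0$.

*Step 2: short-range forces are small in probability.* Let $\kappa=|K-K_\eta|$, so that $\|\kappa\|_1\to0$ as $\eta\to0$. Put
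$$
S(x)=\sum_i1\wedge\Big(\frac1N\sum_{j<i}\kappa(x_i-x_j)\Big).
$$
For $\lambda>0$ and $s\in[0,1]$ we have $e^{\lambda s}\le1+e^\lambda s$. Integrating in $x_N,x_{N-1},\dots$ in turn gives $\int e^{\lambda S}dx\le(1+e^\lambda\|\kappa\|_1)^N$. By the entropy inequality,
$$\frac1N\mathbb ES(X(t))\le\frac{C_t+e^\lambda\|\kappa\|_1}\lambda .$$
The same bound holds with $j>i$ in place of $j<i$, and $K_\eta(0)=0$. Let $\eta\to0$ and then $\lambda\to\infty$. Dominated convergence in $t$ gives
$$
\epsilon(\eta):=\sup_N\frac1N\sum_i\mathbb E\int_0^T1\wedge|F_i-K_\eta*L_{N,t}(X_i)|\,dt\longrightarrow0 .\tag{8}
$$

*Step 3: the limit dynamics.* Put $A_i=\int_0^\cdot F_i$ and $U_i=\int_0^\cdot u_i$. Let $\Pi_N$ be the empirical measure of the paths $(X_i,A_i,U_i,W_i)$. By (7) and the cost bound, the mean measures $\mathbb E\Pi_N$ are tight. So $(\Pi_N)$ is tight.

Let $\Pi$ be a subsequential limit in law, with first marginal $\mathbf Q$. Almost surely, the following hold under $\Pi$.

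- $X=X_0+A+U+\sqrt{2\sigma}\,W$, because this relation is closed.
- $\dot A$ and $\dot U$ belong to $L^2(dt\,d\Pi)$, by lower semicontinuity.
- $W$ is a Brownian motion in the filtration of all four coordinates.

For the last point, take $\varphi\in C_c^\infty$ and a bounded continuous function $\Psi$ of the paths up to time $s$. The $\Pi_N$-integral of
$$\Psi\cdot\Big(\varphi(W_t)-\varphi(W_s)-\frac12\int_s^t\Delta\varphi(W_r)\,dr\Big)$$
is an average of $N$ bounded orthogonal martingale increments. So it tends to $0$ in $L^2$. Countably many such tests suffice.

Lower semicontinuity also gives
$$
\frac1{4\sigma}\,\mathbb E\int\!\!\int_0^T|\dot U|^2dt\,d\Pi\le\liminf\mathcal C_N.\tag{9}
$$
By (F1), $\mathbf Q_t$ is absolutely continuous for all $t>0$.

*Step 4: identification of $A$.* Let $[z]_M$ be the projection of $z$ onto the closed ball of radius $M\ge1$. Put $a_t=[K_\eta*\mathbf Q_t(X_t)]_M$. The two quantities
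$$
\int 1\wedge\sup_t\Big|A_t-\int_0^ta_s\,ds\Big|\,d\Pi,\qquad \int\!\!\int_0^T|a_t|^2dt\,d\Pi
$$
are bounded continuous functions of $\Pi$. Evaluated at $\Pi_N$, their expectations are at most $C/M+2M\epsilon(\eta)$ and $C+4M^2\epsilon(\eta)$, by (7) and (8). These bounds pass to $\Pi$.

As $\eta\to0$, $K_\eta*\mathbf Q_t\to E_{\mathbf Q_t}$ Lebesgue-a.e., hence $\mathbf Q_t$-a.e. Let $\eta\to0$ and then $M\to\infty$. The second bound gives $\mathbb E\int_0^TJ(\mathbf Q_t)\,dt\le C$. The first then gives $\dot A_t=E_{\mathbf Q_t}(X_t)$.

By (F1), $\mathbf Q$ belongs to $\mathcal D$ and has drift $E_{\mathbf Q_t}(X_t)+\mathbb E_\Pi[\dot U_t\mid X_{[0,t]}]$. Jensen's inequality and (9) give the liminf inequality. If $u_i=f(X_i)$, the closed relation $U=\int_0^\cdot f_t(X)\,dt$ passes to $\Pi$. ∎

## 5. Recovery by a single feedback

Fix an initial law $\gamma$ with $E_\gamma\in L^\infty$. We call $Q^b$, with marginals $\nu_t$ and $\nu_0=\gamma$, *regular* if for some $\delta>0$:

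- $b=0$ on $[0,\delta]$, and $\sup_{t\ge\delta}\|\nu_t\|_\infty<\infty$;
- the fields $E_{\nu_t}$, $t>0$, are continuous and uniformly bounded.

In that case $f_t(\omega)=b_t(\omega)-E_{\nu_t}(\omega_t)$, with $f_0=0$, is a feedback.

The uniqueness argument below is a path-space version of the modulated energy and entropy method of [21, 3].

**Proposition 9.** *Let $Q^b$ be regular. Suppose $\sup_N\mathbb E\mathcal H_N(X(0))<\infty$ and $L_{N,0}\to\gamma$ in probability. With the controls $u_i=f(X_i)$, we have $L_N\to Q^b$ in probability and $\mathcal C_N\to\mathcal A(Q^b)$.*

*Proof.* By Proposition 8, every limit point is carried by laws $Q\in\mathcal D$ with $Q_0=\gamma$ and drift $b_t(X)+G_t(X_t)$. Here $G_t=E_{\mu_t}-E_{\nu_t}$ and $\mu_t=Q_t$. We show that any such $Q$ equals $Q^b$. Convergence of the cost then follows, because $\int_0^T|f_t|^2dt$ is bounded and continuous on $\Omega$.

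Put $\Lambda(t)=\int_0^t\int|G_s|^2d\mu_s\,ds$, which is finite. By (F1), the restrictions to $[0,t]$ satisfy $H(Q|Q^b)\le\Lambda(t)/(4\sigma)$. Let
$$
w_t=\mu_t-\nu_t,\qquad G_t^\eta=K_\eta*w_t,\qquad e_\eta(t)=\frac12\iint g_\eta(x-y)\,dw_t\,dw_t .
$$
Then $e_\eta(0)=0$. Fourier expansion gives $\|G_t^\eta\|_2^2\le2e_\eta(t)$ and $\int\Delta(g_\eta*w_t)\,dw_t\le0$. By Itô's formula,
$$
e_\eta'(t)\le-\int G_t^\eta\cdot G_t\,d\mu_t-\int_\Omega G_t^\eta(\omega_t)\cdot b_t(\omega)\,d(Q-Q^b).\tag{10}
$$

The last term vanishes for $t\le\delta$. For $t>\delta$ we use, on $[0,t]$, the inequality
$$
\Big|\int\psi\,d(Q-Q^b)\Big|^2\le2H(Q|Q^b)\int\psi^2\,d(Q+Q^b).
$$
It follows from Cauchy–Schwarz and the Hellinger bound $\int(\sqrt{dQ}-\sqrt{dQ^b})^2\le H(Q|Q^b)$. Since $b$ and $\nu_t$ are bounded, the last term of (10) is at most
$$
\frac12\int|G_t^\eta|^2d\mu_t+C\big(e_\eta(t)+\Lambda(t)\big),
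$$
with $C$ independent of $\eta$.

By Lemma 7 for $\mu$ and bounded convergence for $\nu$, we have $G^\eta\to G$ in $L^2(d\mu_t\,dt)$. Integrating (10) therefore gives
$$
e_\eta(t)+\tfrac12\Lambda(t)\le o(1)+C\int_0^t(e_\eta+\Lambda)\,ds,
$$
where $o(1)\to0$ as $\eta\to0$, uniformly in $t$. Gronwall's lemma yields $\Lambda\equiv0$. Hence $Q=Q^b$. ∎

**Proposition 10.** *Every $Q\in\mathcal D$ with $Q_0=\gamma$ is a weak limit of regular laws whose actions converge to $\mathcal A(Q)$.*

*Proof. Step 1: an initial layer.* Let $X$ have any law $Q'$ with $Q'_0=\gamma$ and square-integrable drift $\beta'$. Let $\tau_\delta Q'$ be the law of
$$Y_t=X_{(t-\delta)_+}+Z_{t\wedge\delta}.$$
The marginals of $Y$ are $\gamma*p_t$ for $t\le\delta$ and $Q'_{t-\delta}*p_\delta$ for $t\ge\delta$. Its drift is $1_{t>\delta}\,\beta'_{t-\delta}(X)$, where $X_s=Y_{s+\delta}-Y_\delta+Y_0$ is a continuous function of $Y$. In particular, $\tau_\delta Q'$ is regular whenever $\beta'$ is a feedback. In all cases,
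$$
4\sigma\mathcal A(\tau_\delta Q')=\int_0^\delta J(\gamma*p_t)\,dt+\mathbb E\int_0^{T-\delta}|\beta_t'-K_\delta*Q'_t(X_t+Z_\delta)|^2dt.\tag{11}
$$
The first term is at most $\delta\|E_\gamma\|_\infty^2$. By Lemma 7, $\mathcal A(\tau_\delta Q)\to\mathcal A(Q)$ as $\delta\to0$. Clearly $\tau_\delta Q\to Q$. It remains to approximate $\tau_\delta Q$ for fixed $\delta$.

*Step 2: replacing the drift by a feedback.* Let $\beta$ be the drift of $Q$. Step processes with bounded continuous adapted coefficients are dense among progressive processes in $L^2(dt\,dQ)$. So we can choose feedbacks $\beta^k\to\beta$ in that space. By (F1) and Pinsker's inequality, $Q^{\beta^k}\to Q$ in total variation.

Put $S_t^k=\int_0^t|\beta^k|^2$ and $S=\int_0^T|\beta|^2$, and define
$$
\beta_t^{k,n}=\min\big(1,(n+1-S_t^k)_+\big)\,\beta_t^k,\qquad Q^{k,n}=Q^{\beta^{k,n}} .
$$
These are feedbacks, and $\int_0^T|\beta^{k,n}|^2\le n+1$. The Girsanov densities of $Q^{k,n}$ and $Q^{\beta^k}$ agree on $\{S_T^k\le n\}$. Since $S\in L^1(Q)$,
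$$
\limsup_{k\to\infty}\|Q^{k,n}-Q\|_{TV}\le C\,Q(S\ge n)=o(1/n).
$$

Take $Q'=Q^{k,n}$ in (11). The random variable under the expectation is bounded by $C_\delta n$. Replacing the law of $X$ by $Q$ therefore causes an error that vanishes as $k\to\infty$ and then $n\to\infty$.

In the same limit, $\beta^{k,n}\to\beta$ in $L^2(dt\,dQ)$, and $K_\delta*Q_t^{k,n}\to K_\delta*Q_t$ uniformly. So the regular laws $\tau_\delta Q^{k,n}$ converge to $\tau_\delta Q$, and their actions converge to $\mathcal A(\tau_\delta Q)$. ∎

## 6. Proofs of Theorems 1 and 2

We first establish two statements.

**(Γ1)** If $H(R^N|P^N)\le CN$ along a subsequence, then $L_N$ is tight under $R^N$. Along any further subsequence on which $L_N$ converges in law to $\mathbf Q$,
$$\mathbb EI(\mathbf Q)\le\liminf N^{-1}H(R^N|P^N).$$

**(Γ2)** Let $I(Q)<\infty$, let $O\ni Q$ be open, and let $\varepsilon>0$. Then there are laws $R^N$ with
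$$R^N(L_N\in O)\to1,\qquad \limsup N^{-1}H(R^N|P^N)\le I(Q)+\varepsilon .$$

**Case (D).** Statement (Γ1) follows from (F2) and Proposition 8. Statement (Γ2) follows from (F2) and Propositions 9 and 10.

**Case (G).** Let $\mathcal E_\eta\ge0$ be the energy with kernel $g_\eta$. It is weakly continuous, and $\liminf_{\eta\to0}\mathcal E_\eta\ge\mathcal E$ by Fatou's lemma. Since $\partial_\eta g_\eta=\sigma(1-p_\eta)$, we have $g_\eta\le g+\sigma\eta$. Hence
$$
\mathcal H_N(X(0))\ge\mathcal E_\eta(L_{N,0})-\frac{g_\eta(0)}{2N}-\frac{\sigma\eta}2.\tag{12}
$$
Thus $\inf\mathcal H_N\ge-o(1)$. Also $\mathcal Z_N\ge1$ by Jensen's inequality. So $\log\mathcal Z_N=o(N)$, and
$$
N^{-1}H(R_0^N|\pi^N)=N^{-1}\operatorname{Ent}(R_0^N)+\sigma^{-1}\mathbb E\mathcal H_N(X(0))+o(1).\tag{13}
$$

*Proof of (Γ1).* By (13) the mean initial energy is bounded, so (F2) and Proposition 8 apply. By (12), $\liminf\mathbb E\mathcal H_N(X(0))\ge\mathbb E\mathcal E(\mathbf Q_0)$.

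For the entropy we use the standard argument from [7, Ch. 2]. Let $\bar\mu_N$ be the average over $i$ of the conditional law of $X_i(0)$ given $(X_j(0))_{j<i}$. The chain rule and convexity give $N^{-1}\operatorname{Ent}(R_0^N)\ge\mathbb E\operatorname{Ent}(\bar\mu_N)$. By the martingale law of large numbers, $\bar\mu_N-L_{N,0}\to0$ weakly in probability. Lower semicontinuity then gives $\liminf N^{-1}\operatorname{Ent}(R_0^N)\ge\mathbb E\operatorname{Ent}(\mathbf Q_0)$.

Adding the bounds for the entropy, the energy and the cost proves (Γ1).

*Proof of (Γ2).* Let $X$ have law $Q$ and drift $\beta$. Let $Q^{(\eta)}$ be the law of the shifted path $X+Z_\eta$. Its initial law $\gamma=Q_0*p_\eta$ is smooth, and $I_0(\gamma)\le I_0(Q_0)+\eta$. By (F1), Jensen's inequality and Lemma 7,
$$
\mathcal A(Q^{(\eta)})\le\frac1{4\sigma}\mathbb E\int_0^T|\beta_t-K_\eta*Q_t(X_t+Z_\eta)|^2dt\longrightarrow\mathcal A(Q).
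$$
Fix $\eta$ so small that $Q^{(\eta)}\in O$ and $I(Q^{(\eta)})<I(Q)+\varepsilon$. Apply Propositions 10 and 9 to $Q^{(\eta)}$, with $R_0^N=\gamma^{\otimes N}$. By (13), $N^{-1}H(\gamma^{\otimes N}|\pi^N)\to I_0(\gamma)$. Together with (F2), this proves (Γ2).

**Upper bound.** Let $\mathcal F\subset\mathcal P(\Omega)$ be closed. We may assume that $\limsup N^{-1}\log P^N(L_N\in\mathcal F)>-\infty$. Pass to a subsequence attaining this limit. The conditioned laws $R^N=P^N(\,\cdot\mid L_N\in\mathcal F)$ satisfy
$$H(R^N|P^N)=-\log P^N(L_N\in\mathcal F).$$
Every limit $\mathbf Q$ lies in $\mathcal F$ a.s. So (Γ1) gives $\limsup N^{-1}\log P^N(L_N\in\mathcal F)\le-\inf_{\mathcal F}I$.

**Lower bound.** For open $O$, combine (Γ2) with the entropy inequality
$$
\log P^N(L_N\in O)\ge-\frac{H(R^N|P^N)+\log2}{R^N(L_N\in O)} .
$$
This gives $\liminf N^{-1}\log P^N(L_N\in O)\ge-\inf_OI$.

**Compact level sets.** Let $I(Q^k)\le a$ for all $k$. By (Γ2), choose increasing $N_k$ and laws $R^{N_k}$ such that $H(R^{N_k}|P^{N_k})\le(a+1/k)N_k$ and $L_{N_k}$ is within $1/k$ of $Q^k$ with probability at least $1-1/k$. By (Γ1), a subsequence of $\delta_{Q^k}$ converges weakly. Its limit is necessarily a Dirac mass $\delta_Q$. Along this subsequence $Q^k\to Q$, and (Γ1) gives $I(Q)\le a$.

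**Time marginals.** The map $Q\mapsto(Q_t)_t$ is continuous, so the contraction principle applies. It remains to identify the contracted rate with (2).

For $Q\in\mathcal D$, the field $u_t(x)=\mathbb E[\beta_t|X_t=x]-E_{Q_t}(x)$ is admissible in (2). By Jensen's inequality it costs at most $\mathcal A(Q)$.

Conversely, we use the superposition principle [2], with the torus embedded in Euclidean space. It states that a weakly continuous probability solution of $\partial_t\mu=\sigma\Delta\mu-\operatorname{div}(\mu v)$ with $v\in L^1(d\mu_t\,dt)$ is the flow of marginals of a weak solution of $dX=v_t(X_t)\,dt+\sqrt{2\sigma}\,dW$. Applied to $v=E_\mu+u$, it gives a law in $\mathcal D$ whose action equals the cost of $u$. This proves Theorem 1. ∎

**Proof of Theorem 2.** The minimum exists because $I$ is good. Nearly optimal systems have bounded cost, by comparison with $u=0$. Proposition 8 then shows that the liminf of the infima is at least $\min(I+\Phi)$.

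By Proposition 10, choose a regular law $Q^b$ with $(I+\Phi)(Q^b)<\min(I+\Phi)+\varepsilon/2$. By Proposition 9, its feedback gives $\mathcal C_N+\mathbb E\Phi(L_N)\to(I+\Phi)(Q^b)$. Both claims follow. ∎
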